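\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Hn}{\mathbb H^n}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\E}{\mathbb E}
\newcommand{\wX}{\widetilde X}
\newcommand{\wA}{\widetilde A}

\begin{document}

\title[On branched coverings of hyperbolic manifolds]{On branched coverings of high dimensional hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a finite regular covering of a closed hyperbolic $n$-manifold, branched along a nonempty embedded totally geodesic submanifold of codimension $2$. We prove that if $n$ exceeds an absolute constant, then $X$ is not homotopy equivalent to a hyperbolic manifold. Thus no Gromov--Thurston manifold of large dimension is hyperbolic, whatever its degree and its branch locus. In every even dimension $n\geq 4$, the same conclusion holds once the local degrees exceed an absolute constant.
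\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed hyperbolic $n$-manifold and let $\Sigma\subset M$ be a nonempty, closed, embedded, totally geodesic submanifold of codimension $2$, possibly disconnected. A \emph{covering branched along $\Sigma$} is a map $\pi:X\to M$ from a closed connected manifold which is a finite covering over $M-\Sigma$ and has the form $(z,\zeta)\mapsto(z,\zeta^k)$ on $\mathbb R^{n-2}\times\mathbb C$ near each point above $\Sigma$. We require that every \emph{local degree} $k$ be at least $2$. The covering is \emph{regular} if it is so over $M-\Sigma$. The best known examples are the cyclic coverings introduced by Gromov and Thurston \cite{GT}, now called \emph{Gromov--Thurston manifolds}.

These manifolds carry metrics of negative curvature. In dimension $3$ they are therefore hyperbolic, by geometrization. In dimension $n\geq4$ they are conjectured never to be hyperbolic. The problem goes back to \cite{GT}, and it is stated for all finite branched coverings as part of the conjecture in the introduction of Hamenst\"adt's article \cite{Ha}.

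The known results concern special pairs $(M,\Sigma)$. For the pairs which they constructed, Gromov and Thurston showed that only finitely many of the cyclic coverings can be hyperbolic. Fine--Premoselli \cite{FP} found Einstein metrics of nonconstant curvature on certain $4$-dimensional examples, and these examples are not hyperbolic by a theorem of Besson--Courtois--Gallot \cite{BCG}. Hamenst\"adt--J\"ackel \cite{HJ} treated the case in which $\Sigma$ bounds in a hypersurface fixed by an isometric involution of $M$. They proved that at most one degree divisible by $4$ gives a hyperbolic manifold. Under the same assumption, Hamenst\"adt \cite{Ha} showed that at most one degree does so altogether. The general statement was announced in a remark in \cite{HJ}, but the later article \cite{Ha} records it as a conjecture.

We prove the conjecture for regular coverings in all sufficiently large dimensions. No assumption is made on the degree, on symmetries of $M$, or on the normal injectivity radius of $\Sigma$.

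\begin{theorem}\label{thm:high}
There is an absolute constant $n_0$ with the following property. Let $n\geq n_0$, let $M$ and $\Sigma$ be as above, and let $X\to M$ be a regular covering branched along $\Sigma$. Then $X$ is not homotopy equivalent to a closed hyperbolic manifold.
\end{theorem}

Classical rigidity theorems then give a stronger conclusion.

\begin{corollary}\label{cor:sym}
Let $X$ be as in Theorem \ref{thm:high}. Then $\pi_1(X)$ is not quasi-isometric to $\Hn$, and $X$ is not homotopy equivalent to any closed locally symmetric manifold.
\end{corollary}

In even dimensions the Gauss--Bonnet formula determines the volume of a hypothetical hyperbolic metric on $X$. This allows us to go down to dimension $4$, with a bound on the degree which does not depend on $(M,\Sigma)$.

\begin{theorem}\label{thm:even}
There is an absolute constant $k_0$ with the following property. Let $n\geq4$ be even and let $X\to M$ be a regular covering branched along $\Sigma$, with all local degrees at least $k_0$. Then $X$ is not homotopy equivalent to a closed hyperbolic manifold.
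\end{theorem}

The two theorems together give the following.

\begin{corollary}
There are at most finitely many pairs $(n,k)$, with $n\geq4$ even and $k\geq2$, for which some Gromov--Thurston $n$-manifold of degree $k$ is hyperbolic.
\end{corollary}

We have not computed $n_0$ or $k_0$. The remaining cases with $n<n_0$ are not settled here, and neither is the case of irregular coverings with different local degrees over one component of $\Sigma$.

Our proof uses the barycenter method of Douady--Earle \cite{DE} and Besson--Courtois--Gallot \cite{BCG}. If $X$ is hyperbolic, then its quotient by the deck group is a hyperbolic orbifold $O$. We construct barycenter maps $\Phi$ from $M-\Sigma$ to $O$ and $F$ from $O$ to $M$. Their composition extends to a map homotopic to the identity. This forces both maps to be almost isometric outside a set of volume $e^{o(n)}\vol(\Sigma)$. On the other hand, an embedded tube around part of $\Sigma$ has volume at least $e^{cn}\vol(\Sigma)$. Hence $\Phi$ is almost isometric along an entire meridian, and it follows that this meridian has trivial holonomy in $O$, which is absurd.

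The main difficulty is that many sheets of $\Sigma$ may come very close to each other, and we cannot control the Jacobian of $\Phi$ at such places. For this reason we replace the Jacobian by an average of minors of a fixed size $p$, independent of $n$. The error then grows only like the $p$-th power of the inverse distance between sheets, and a positivity argument shows that this is integrable.

\subsection*{Structure of the paper}
Section \ref{sec:pre} contains the facts we need on branched coverings, harmonic measures and barycenters. The substitute for the Jacobian is studied in Section \ref{sec:jac}, and the distance between sheets of $\Sigma$ in Section \ref{sec:tube}. The maps $F$ and $\Phi$ are built in Section \ref{sec:maps}. Theorem \ref{thm:high} and Corollary \ref{cor:sym} are proved in Section \ref{sec:high}, and Theorem \ref{thm:even} in Section \ref{sec:even}.

\section{Preliminaries}\label{sec:pre}

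Throughout, $n\geq4$, $m=n-1$, $g$ is the hyperbolic metric and $\Delta=\Div\nabla$. The letter $C$ denotes a positive absolute constant which may change from line to line. The norm of a tensor is its supremum on unit vectors. An invariant function on a covering space is identified with a function on the quotient.

\subsection{Branched coverings}\label{sub:cov}

Let $\pi:X\to M=\Gamma\backslash\Hn$ be a regular covering branched along $\Sigma$. After pulling back to the orientation covering of $M$, we may assume that $M$ and $X$ are oriented. The components of the preimage of $\Sigma$ in $\Hn$ are pairwise disjoint subspaces of codimension $2$, which we call \emph{axes}. By compactness, distinct axes are at positive distance from each other.

The length metric pulled back to the universal covering $\wX$ has cone angles greater than $2\pi$ and is $\mathrm{CAT}(-1)$; see \cite{GT} or \cite[Section 2]{SV}. In particular $X$ is aspherical, and every finite group of isometries of $\wX$ has a fixed point. Let $\Lambda$ be the group of all lifts to $\wX$ of deck transformations of $\pi$. It contains $\pi_1(X)$ as a normal subgroup of index $\deg\pi$. A lift $q:\wX\to\Hn$ of $\pi$ is equivariant for a surjection
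$$\rho:\Lambda\to\Gamma .$$
Put $N=\ker\rho$, and let $Y\subset\wX$ be the complement of the preimage of the axes. Then $Y$ is a connected, incomplete hyperbolic manifold with $\Lambda\backslash Y=M-\Sigma$, and $N\backslash Y$ is the complement of the axes in $\Hn$. A meridian of an axis has nontrivial monodromy in $N$.

Each component $\wA$ of $\wX-Y$ is mapped isometrically onto an axis. Its pointwise stabilizer $R_{\wA}\subset N$ is cyclic, of order the local degree. Since fixed sets are convex and $\Lambda$ acts freely on $Y$, the fixed set of any nontrivial element of $R_{\wA}$ is exactly $\wA$.

\begin{lemma}\label{lem:j}
If $X$ is homotopy equivalent to a closed hyperbolic manifold, then there is an isomorphism $j$ of $\Lambda$ onto a uniform lattice in $\mathrm{Isom}(\Hn)$.
\end{lemma}

\begin{proof}
Embed $\pi_1(X)$ as a uniform lattice. By Mostow rigidity, conjugation by $\gamma\in\Lambda$ on $\pi_1(X)$ is realized by a unique isometry $j(\gamma)$. The homomorphism $j$ extends the embedding, so its image is a uniform lattice and its kernel is finite. A nontrivial element of the kernel would have some $\wA$ as its fixed set and would commute with $\pi_1(X)$. The lattice $\rho(\pi_1(X))$ would then preserve an axis, which is impossible.
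\end{proof}

\subsection{Harmonic families of measures}

We need interior estimates which are polynomial in the dimension.

\begin{lemma}\label{lem:der}
Let $h$ be a positive harmonic function on a ball $B(x,t)\subset\Hn$ with $t\leq1$. Then $|\nabla^ih(x)|\leq C(n/t)^ih(x)$ for $i=1,2,3$.
\end{lemma}

\begin{proof}
Put $t_1=t/2$ and $t_0=(1-1/n)t_1$. Choose a smooth function $\vartheta\geq0$ equal to $1$ on $[0,t_0]$ and to $0$ on $[t_1,\infty)$, with $|\vartheta^{(i)}|\leq C(n/t)^i$. For $x'$ near $x$, the value $h(x')$ is the mean of $h$ with the weight $\vartheta(d(x',\cdot))$. Differentiating in $x'$ and using the mean value property again, we get
$$|\nabla^ih(x)|\leq C(n/t)^i\,\frac{\vol\, B(x,t_1)}{\vol\, B(x,t_0)}\,h(x).$$
The ratio of volumes is at most $(1-1/n)^{-2n}\leq16$.
\end{proof}

Let $B$ be a compact metrizable space. A family $(\mu_x)$ of probability measures on $B$, indexed by a connected Riemannian manifold, is \emph{harmonic} if $x\mapsto\int\varphi\,d\mu_x$ is harmonic for every continuous $\varphi$. The same then holds for bounded Borel functions. By Harnack's inequality and martingale convergence, $d\mu_x(b)=h_b(x)\,d\mu_{x_0}(b)$, where $h_b$ is a positive harmonic function with $h_b(x_0)=1$ for almost every $b$. More generally, we call a family \emph{smooth} if it has densities with respect to a fixed probability measure which are smooth in $x$, with all derivatives locally bounded uniformly in $b$.

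\begin{definition}
The \emph{speed} of a smooth family at $x$ is the least number $L(x)$ such that, for all continuous $\varphi$,
$$\Big|\nabla\int\varphi\,d\mu_x\Big|\leq L(x)\,\|\varphi\|_{L^2(\mu_x)}.$$
\end{definition}

For a harmonic family, $L(x)^2$ is the largest eigenvalue of the Fisher form
$$\mathcal I_x(v,v)=\int\langle\nabla\log h_b(x),v\rangle^2\,d\mu_x(b).$$
Passing to a marginal replaces $\nabla\log h_b$ by a conditional expectation, so it does not increase $\mathcal I_x$. Let $w(y,\eta)$ be the unit vector at $y\in\Hn$ pointing to $\eta\in\partial\Hn$. For the family of visual measures we have $\nabla\log h_\eta=m\,w(\cdot,\eta)$, and hence $\mathcal I=(m^2/n)\,g$.

The next lemma is a case of Garnett's existence theorem \cite{Ga}.

\begin{lemma}\label{lem:exist}
Suppose that $\Lambda$ acts faithfully, properly and cocompactly by isometries on a connected Riemannian manifold $Z$, and by homeomorphisms on $B$. Then there is an equivariant harmonic family of measures on $B$ indexed by $Z$.
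\end{lemma}

\begin{proof}
The measurable equivariant families form a nonempty, convex, weak-$*$ compact subset of the dual of $L^1(Z;C(B))$. The heat semigroup acts on it by commuting continuous affine maps. The Markov--Kakutani theorem gives a fixed point, which is a harmonic family.
\end{proof}

\begin{lemma}\label{lem:atom}
Suppose that $\Lambda$ acts on $\partial\Hn$ through a homomorphism onto a lattice. Then an equivariant harmonic family of measures on $\partial\Hn$, indexed either by a manifold $Z$ as above or by $Y$, has no atoms.
\end{lemma}

\begin{proof}
The function $a(x)=\max_\eta\mu_x(\{\eta\})$ is bounded, continuous, subharmonic and invariant. It is therefore constant. In the case of $Y$ we use here that a submanifold of codimension $2$ is removable for bounded subharmonic functions. Suppose that $a>0$. If $\mu_x(\{\eta\})=a$ for one $x$, then this holds for all $x$ by the maximum principle. Such points $\eta$ form a nonempty finite set invariant under a lattice, a contradiction.
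\end{proof}

\subsection{Barycenters}

A probability measure $\mu$ on $\partial\Hn$ without atoms has a \emph{barycenter}, the unique $y\in\Hn$ with $\int w(y,\eta)\,d\mu(\eta)=0$; see \cite{DE,BCG}. For a smooth family of such measures, let $\Phi(x)$ be the barycenter of $\mu_x$ and put
$$H=H(x)=\int w(\Phi(x),\eta)\otimes w(\Phi(x),\eta)\,d\mu_x(\eta).$$
Then $0\leq H<\Id$ and $\operatorname{tr}H=1$. Since $\nabla w=-(\Id-w\otimes w)$, the implicit function theorem shows that $\Phi$ is smooth and that
$$\langle(\Id-H)\,d\Phi(v),v'\rangle=\partial_v\int\langle w(y,\eta),v'\rangle\,d\mu_x(\eta),$$
where $y=\Phi(x)$ and $v'\in T_y\Hn$ are held fixed on the right. The right side is at most $L|v|\langle Hv',v'\rangle^{1/2}$ in absolute value. Hence
\begin{equation}\label{eq:bar}
d\Phi\,d\Phi^*\leq L^2\,H(\Id-H)^{-2}.
\end{equation}

\begin{lemma}\label{lem:reg}
There are absolute constants $C_0,C_1$ with the following property. Let $\Phi$ be the barycenter map of a harmonic family without atoms indexed by a ball $B(x,1/40)\subset\Hn$, and suppose that $H(x)\leq\frac13\Id$. Then
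$$|\nabla^i\Phi|\leq n^{C_0}\quad\text{on }B(x,n^{-C_0}),\qquad i=1,2,3.$$
If moreover all singular values of $d\Phi_x$ are at least $1/2$, then $\Phi$ is injective on $B(x,n^{-C_1})$.
\end{lemma}

\begin{proof}
Differentiate the identity $\int w(\Phi,\eta)h_\eta\,d\mu_{x_0}(\eta)=0$ covariantly $i$ times. The only term containing $\nabla^i\Phi$ is $-(\Id-H)\nabla^i\Phi$. The first three derivatives of $w$ are bounded by $C$, and $|\nabla^ih_\eta|\leq n^Ch_\eta$ on $B(x,1/80)$ by Lemma \ref{lem:der}. By induction on $i$, we get $|\nabla^i\Phi|\leq n^C$ at all points of this ball where $H\leq\frac12\Id$. At these points we also have $|\nabla H|\leq n^C$. So the inequality $H\leq\frac12\Id$ persists on a ball of radius $n^{-C}$, which proves the first assertion.

Under the additional assumption, the singular values are at least $1/4$ on a smaller ball of radius $n^{-C}$. Let $y(s)$ be the image of a unit speed geodesic in this ball. In the hyperboloid model, with the Euclidean norm associated with $y(0)$, we have $|y'(0)|\geq1/4$ and $|y''|\leq n^C$. Thus $y(s)\neq y(0)$ for $0<s<n^{-C}$.
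\end{proof}

\section{A substitute for the Jacobian}\label{sec:jac}

Fix $p=40$. In this section $n$ is larger than a suitable absolute constant. Let $e_p$ be the $p$-th elementary symmetric function. For a linear map $S$ between Euclidean $n$-spaces with singular values $s_i$, define $J(S)\geq0$ by
$$J(S)^2=\binom np^{-1}e_p(s_1^2,\ldots,s_n^2).$$
Equivalently, $J(S)^2=\E\,|(\wedge^pS)\sigma|^2$, where $\sigma$ is the unit $p$-vector of a uniformly distributed oriented $p$-plane.

\subsection{A lower bound}

We average over totally geodesic subspaces, as in Gromov's foliated Plateau problem \cite{Gr}.

\begin{proposition}\label{prop:lower}
Let $G:\Hn\to\Hn$ be a smooth map commuting with $\Gamma$. There is a function $D_G$ on $M$ such that $\int_MD_G=\vol(M)$ and
$$D_G(x)\leq J(S)J(T)$$
whenever $dG_x=T\circ S$ is a factorization through a Euclidean $n$-space.
\end{proposition}

\begin{proof}
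For an oriented $p$-plane $\sigma$ at $x$, let $P$ be the totally geodesic subspace tangent to $\sigma$, with volume form $\mathrm{vol}_P$ and nearest point projection $\pi_P$. Put $G_P=\pi_P\circ G|_P$, and let $D_G(x)$ be the mean of $\Jac G_P(x)$ over $\sigma$.

The geodesic homotopy from the identity to $G_P$ gives a primitive of $G_P^*\mathrm{vol}_P-\mathrm{vol}_P$, and thus a vector field on $P$ with divergence $\Jac G_P-1$. This field depends smoothly and equivariantly on $P$. Associate with each orthonormal frame the subspace $P$ tangent to its first $p$ vectors. On the frame bundle of $M$ we obtain
$$\Jac G_P-1=\sum_{i=1}^p\xi_i a_i,$$
where the $a_i$ are the components of the field and $\xi_i$ generates parallel transport along the $i$-th vector. These flows preserve the Haar measure. Hence $\int_MD_G=\vol(M)$.

Now fix $x$, put $y=G(x)$, and let $\omega$ be the $p$-vector at $y$ dual to $\pi_P^*\mathrm{vol}_P$. Then
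$$\Jac G_P(x)=\langle(\wedge^pS)\sigma,(\wedge^pT^*)\omega\rangle.$$
By the Cauchy--Schwarz inequality it is enough to prove that
\begin{equation}\label{eq:omega}
\E(\omega\otimes\omega)\leq\binom np^{-1}\Id.
\end{equation}
Equality holds if $y=x$. Otherwise let $u$ be the unit vector at $y$ tangent to $[x,y]$. The left side is invariant under the group $\mathrm O(n-1)$ fixing $x$ and $y$. So it is a scalar on each of the inequivalent irreducible summands $u\wedge(\wedge^{p-1}u^\perp)$ and $\wedge^pu^\perp$. Write $\omega=\omega_1+\omega_2$ accordingly. Comparing traces, we must show that
$$\E|\omega_1|^2\leq p/n\quad\text{and}\quad\E|\omega_2|^2\leq1-p/n.$$

Let $b$ be the squared sine of the angle between $[x,y]$ and $P$, so that $\E b=1-p/n$. With $s=\sinh^2d(x,y)$ we have $\cosh^2d(y,P)=1+sb$. The $p$-vector $\omega$ is simple, has norm $(1+sb)^{-p/2}$, and spans the plane orthogonal to the fibre of $\pi_P$. In the right triangle with vertices $x,\pi_P(y),y$, the squared sine of the angle at $y$ is $(1-b)/(1+sb)$. This is the squared length of the projection of $u$ to that plane. Therefore
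$$|\omega_1|^2=\frac{1-b}{(1+sb)^{p+1}},\qquad|\omega_2|^2=\frac{b(1+s)}{(1+sb)^{p+1}}.$$
The first bound is now clear. For the second, put $\lambda=1/(1+s)$. By Bernoulli's inequality and the convexity of $t\mapsto1/t$,
$$|\omega_2|^2\leq\frac{b}{\lambda+(1-\lambda)(p+1)b}\leq\lambda b+\frac{1-\lambda}{p+1}.$$
Since $1/(p+1)\leq1-p/n$, this proves (\ref{eq:omega}).
\end{proof}

\subsection{An upper bound}

Put $\psi(t)=t/(1-t)^2$. For $\lambda_1,\ldots,\lambda_n\in[0,1)$ with sum $1$, define
$$Q(\lambda)=\Big(\frac{m^2}n\Big)^p\binom np^{-1}e_p(\psi(\lambda_1),\ldots,\psi(\lambda_n)).$$
Note that $Q(1/n,\ldots,1/n)=1$.

\begin{lemma}\label{lem:Q}
If $\lambda_{\max}>1/4$, then $Q(\lambda)\leq1/2$. Otherwise
$$Q(\lambda)\leq\big(1+(\lambda_{\max}-\lambda_{\min})^2/16\big)^{-1}.$$
\end{lemma}

\begin{proof}
We abbreviate $e_p(\psi(\lambda_1),\ldots,\psi(\lambda_n))$ to $e_p$ and assume $\lambda_1=\lambda_{\max}$. On $[0,1/2]$ we have $\psi(t)\leq t+6t^2$, and so $1+p\psi(t)\leq\exp(pt)$. We also use the inequality $e_l(t_1,t_2,\ldots)\leq p^{-l}\prod(1+pt_i)$ for $t_i\geq0$. If $1/4<\lambda_1\leq1/2$, these give
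\begin{equation}\label{eq:large}
e_p\leq p^{-p}(1+2p)\exp(3p/4).
\end{equation}
If $\lambda_1>1/2$, put $\theta=2(1-\lambda_1)<1$. The numbers $\lambda_i/\theta$ with $i\geq2$ have sum $1/2$ and satisfy $\psi(\lambda_i)\leq\theta\psi(\lambda_i/\theta)$, while $\psi(\lambda_1)\leq4\theta^{-2}$. Hence
$$e_p\leq(4p\,\theta^{p-3}+\theta^p)\,p^{-p}\exp(p/2),$$
and (\ref{eq:large}) holds again. For large $n$ we have $Q\leq2\,p!\,e_p$. As $p!\leq3\sqrt p\,p^p\exp(-p)$, we obtain $Q\leq6\sqrt p\,(1+2p)\exp(-p/4)<1/2$.

Suppose now that all $\lambda_i\leq1/4$. Choose two entries $a,b$, put $s=a+b$ and $u=ab$, and let $E_l$ be the elementary symmetric functions of the other $\psi(\lambda_i)$. From $E_1\leq16/9$ and $lE_l\leq E_1E_{l-1}$ we get $E_{p-1}\leq E_{p-2}/21$ and $E_p\leq E_{p-1}/21$. Since $\psi(a),\psi(b)\leq4/9$, it follows that $e_p\leq E_{p-2}$. Furthermore
$$e_p=E_p+\frac{uE_{p-2}+(s-(4-s)u)E_{p-1}}{(1-s+u)^2}.$$
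For fixed $s\leq1/2$ and $0\leq u\leq s^2/4$, the derivative in $u$ is
$$\frac{(E_{p-2}-(4-s)E_{p-1})(1-s-u)-2sE_{p-1}}{(1-s+u)^3}\geq\Big(\frac{17}{21}\cdot\frac7{16}-\frac1{21}\Big)E_{p-2},$$
which is at least $E_{p-2}/4$. Replacing $a$ and $b$ by their mean increases $u$ by $(a-b)^2/4$. It therefore multiplies $Q$ by at least $1+(a-b)^2/16$. So the maximum of $Q$ on the compact set $\{\lambda_{\max}\leq1/4\}$ is attained at $(1/n,\ldots,1/n)$ and equals $1$. Taking $a=\lambda_{\max}$ and $b=\lambda_{\min}$ finishes the proof.
\end{proof}

The following is an analogue for $J$ of the Jacobian estimate of \cite{BCG} and of its stable form in \cite{BBCG}.

\begin{proposition}\label{prop:upper}
Let $\Phi$ be the barycenter map of a smooth family without atoms indexed by a hyperbolic $n$-manifold. Suppose that $L(x)^2\leq\kappa m^2/n$ with $\kappa\geq1$. Then $J(d\Phi_x)\leq\kappa^{p/2}$. If $\kappa\leq1+\epsilon$ and $J(d\Phi_x)\geq1-\epsilon$ with $\epsilon\leq n^{-6}$, then $H(x)\leq\frac14\Id$ and
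$$|\Phi^*g-g|\leq Cn^2\sqrt\epsilon\quad\text{at }x.$$
\end{proposition}

\begin{proof}
Let $\lambda_i$ be the eigenvalues of $H(x)$. By (\ref{eq:bar}) we have $J(d\Phi_x)^2\leq\kappa^pQ(\lambda)$, and the first assertion follows from Lemma \ref{lem:Q}. In the second, $Q(\lambda)\geq1-C\epsilon$. So $\lambda_{\max}\leq1/4$ and $\lambda_{\max}\leq1/n+C\sqrt\epsilon$. By (\ref{eq:bar}) again, all eigenvalues of $\Phi^*g$ are at most $\beta=1+Cn\sqrt\epsilon$. If $\alpha$ is the least of them, then
$$(1-\epsilon)^2\leq J(d\Phi_x)^2\leq(1-p/n)\beta^p+(p/n)\beta^{p-1}\alpha.$$
This gives $\alpha\geq1-Cn^2\sqrt\epsilon$.
\end{proof}

\section{Construction of a tube around the branch locus}\label{sec:tube}

For a point $z$ of an axis, let $\delta(z)$ be the minimum of $1$ and the distance from $z$ to the other axes. This defines a positive $1$-Lipschitz function on $\Sigma$. If $v$ is a normal vector at $z$ with $|v|<\delta(z)/2$, then $z$ is the unique point of the axes nearest to $\exp_zv$. So the normal exponential map of $\Sigma$ is injective on the set of such vectors.

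We show that $\delta$ is rarely small. The use of a positive definite kernel is modelled on linear programming bounds for packings, as in \cite{CE}.

\begin{proposition}\label{prop:tube}
If $n\geq9$, then for all $t>0$,
$$\vol\{z\in\Sigma\mid\delta(z)\leq t\}\leq8(3t)^{n-3}\,\vol(\Sigma).$$
\end{proposition}

\begin{proof}
Define a measure $\nu$ on $(0,\infty)$ by
$$\nu((0,a])=\int_\Sigma\#\{A'\mid0<\sinh d(z,A')\leq a\}\,dz,$$
where $z$ is lifted to $\Hn$ and $A'$ runs over the axes. We first claim that
\begin{equation}\label{eq:mono}
a^{3-n}\,\nu((0,a])\ \text{ is nondecreasing in }a.
\end{equation}
The stabilizer in $\Gamma$ of an ordered pair $(A,A')$ of distinct axes fixes their common perpendicular, so it is trivial. Hence $\nu((0,a])$ is the sum over the orbits of such pairs of $\vol\{z\in A\mid\sinh d(z,A')\leq a\}$.

In the hyperboloid model, let $U,U'\subset\mathbb R^{n,1}$ be the normal planes of $A,A'$. Their sum contains the Lorentzian plane of the common perpendicular. So it lies in a Lorentzian subspace $V$ of dimension $4$, and $\ell=A\cap V$ is a geodesic. Write a point of $A$ as $z=(\cosh u)z_0+(\sinh u)v$, with $z_0\in\ell$ and $v$ a unit vector in $V^\perp$. The volume element is $\cosh u\,\sinh^{n-4}u\,du\,dv\,dz_0$. Since $\sinh d(z,A')$ is the length of the projection of $z$ to $U'$, it equals $\cosh u\,\sinh d(z_0,A')$. The volume in question is thus a constant multiple of
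$$a^{n-3}\int_\ell\big(\sinh^{-2}d(z_0,A')-a^{-2}\big)_+^{(n-3)/2}\,dz_0.$$
This proves (\ref{eq:mono}).

Next consider the smooth kernel
$$K(x,y)=\sum_{\gamma\in\Gamma}\cosh^{-2n}d(x,\gamma y)$$
on $M\times M$. In the Klein model,
$$\cosh^{-2n}d(x,y)=(1-|x|^2)^n(1-|y|^2)^n(1-x\cdot y)^{-2n}.$$
The last factor is a power series in $x\cdot y$ with positive coefficients, so this kernel is positive definite; compare \cite{FH}. We need the same property for $K$, and since $\Gamma$ is not amenable we check it on the spectrum. The operator with kernel $K$ acts on an eigenfunction of $-\Delta$ with eigenvalue $m^2/4+\varsigma^2$ by the spherical transform of $\cosh^{-2n}$. This transform is a positive constant times
\begin{equation}\label{eq:transform}
\boldsymbol\Gamma\Big(n-\frac m4+\frac{i\varsigma}2\Big)\,\boldsymbol\Gamma\Big(n-\frac m4-\frac{i\varsigma}2\Big),
\end{equation}
where $\boldsymbol\Gamma$ is Euler's function. Indeed, in the upper half space $\mathbb R^m\times(0,\infty)$ the transform is
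$$\int\Big(\frac{2u}{1+u^2+|v|^2}\Big)^{2n}u^{m/2+i\varsigma}\,\frac{dv\,du}{u^n}=\mathrm{const}\int_0^\infty\frac{u^{2n-m/2+i\varsigma}}{(1+u^2)^{2n-m/2}}\,\frac{du}u,$$
which is a beta integral. Here $\varsigma$ is real, or imaginary with $|\varsigma|\leq m/2$, and (\ref{eq:transform}) is positive in both cases. Expanding $K$ in eigenfunctions, we conclude that
\begin{equation}\label{eq:pos}
\int_\Sigma\int_\Sigma\Delta_xK(x,z)\,dz\,dx\leq0.
\end{equation}

By the hyperbolic Pythagorean theorem, $\int_\Sigma K(x,z)\,dz$ is a positive constant times $\sum_A\cosh^{-2n}d(x,A)$. On functions of $r=d(\cdot,A)$, the Laplacian is $\partial_r^2+(\coth r+(n-2)\tanh r)\partial_r$. Hence
$$\Delta\cosh^{-2n}r=2n\,\big((n+3)\tanh^2r-2\big)\cosh^{-2n}r.$$
Consider the finite integrals
$$I_0=\int(1+s^2)^{-n}\,d\nu(s),\qquad I_1=\int s^2(1+s^2)^{-n-1}\,d\nu(s).$$
Separating the axis through $x$ from the others, we can write (\ref{eq:pos}) as
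$$(n+3)I_1-2I_0\leq2\,\vol(\Sigma).$$
On the other hand, (\ref{eq:mono}) gives $\int(1+\lambda^2s^2)^{-n}d\nu(s)\leq\lambda^{3-n}I_0$ for $\lambda\geq1$. Differentiating at $\lambda=1$, we get $2nI_1\geq(n-3)I_0$. Since $(n^2-9)/2n\geq4$, it follows that $I_0\leq\vol(\Sigma)$. Thus $\nu((0,1])\leq2^n\vol(\Sigma)$, and (\ref{eq:mono}) yields
$$\nu((0,a])\leq8(2a)^{n-3}\,\vol(\Sigma)\quad\text{for }a\leq1.$$
For $t\leq1/3$ take $a=\sinh t\leq3t/2$. For $t>1/3$ the assertion is trivial.
\end{proof}

In particular, for all large $n$ we have
\begin{equation}\label{eq:tube}
\int_\Sigma\delta^{-p}\leq C\,\vol(\Sigma)\quad\text{and}\quad\vol\{\delta\geq1/4\}\geq\tfrac12\vol(\Sigma).
\end{equation}

\section{Construction of two equivariant maps}\label{sec:maps}

In this section we assume that $X$ is homotopy equivalent to a closed hyperbolic manifold, and we let $j$ be as in Lemma \ref{lem:j}.

\subsection{The map $F$}

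Let $\Lambda$ act on $\Hn$ by $j$ and on $\partial\Hn$ by $\rho$. Lemmas \ref{lem:exist} and \ref{lem:atom} give an equivariant harmonic family $(\nu_y)_{y\in\Hn}$ without atoms. Its barycenter map $F:\Hn\to\Hn$ satisfies
$$F\circ j(\gamma)=\rho(\gamma)\circ F\qquad(\gamma\in\Lambda).$$
Write $H_F$ for the associated tensor $H$, and put $a_n=\frac12n^{-C_1}$.

\begin{lemma}\label{lem:F}
The family $(\nu_y)$ has speed at most $m/\sqrt n$. If $H_F(y)\leq\frac13\Id$ and all singular values of $dF_y$ are at least $1/2$, then $d(y,j(\tau)y)\geq a_n$ for every nontrivial $\tau\in N$.
\end{lemma}

\begin{proof}
For continuous $\varphi$, Fatou's theorem shows that $y\mapsto\int\varphi\,d\nu_y$ is the Poisson integral of its radial limit $\varphi^*$. By Jensen's inequality, $(\varphi^*)^2\leq(\varphi^2)^*$. So the $L^2$-norm of $\varphi^*$ for the visual measure at $y$ is at most $\|\varphi\|_{L^2(\nu_y)}$. Since the visual measures have speed $m/\sqrt n$, the first assertion follows.

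Under the assumptions of the second, $F$ is injective on $B(y,2a_n)$ by Lemma \ref{lem:reg}. If $\tau\in N$ and $d(y,j(\tau)y)<a_n$, then $j(\tau)$ maps $B(y,a_n)$ into this ball. As $F\circ j(\tau)=F$, it fixes $B(y,a_n)$ pointwise. Hence $\tau=1$.
\end{proof}

\subsection{Harmonic measures on $Y$}

For the rest of this section $n$ is large. Let $\Lambda$ act on $\partial\Hn\times\partial\Hn$ by $(j,\rho)$, and let $r$ denote the distance to $\Sigma$ in $M$.

\begin{lemma}\label{lem:joint}
There is an equivariant harmonic family $(\hat\mu_x)_{x\in Y}$ on $\partial\Hn\times\partial\Hn$ whose first marginal has no atoms and whose second marginal is the visual measure at $q(x)$.
\end{lemma}

\begin{proof}
For each $i\geq1$ choose a smooth $\Lambda$-invariant metric on $\wX$ which equals $q^*g$ on $\{r\geq1/i\}$, and apply Lemma \ref{lem:exist}. By interior estimates, a subsequence of the resulting families converges weakly, locally uniformly on $Y$, to an equivariant harmonic family. Its marginals have no atoms by Lemma \ref{lem:atom}.

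The second marginal is $N$-invariant, so it descends to the complement of the axes. Bounded harmonic functions extend across the axes, and we get a $\Gamma$-equivariant harmonic family $(\lambda_x)_{x\in\Hn}$ without atoms. Let $x_i\to\xi\in\partial\Hn$, and write $x_i=\gamma_iy_i$ with $\gamma_i\in\Gamma$ and $(y_i)$ bounded. Along a subsequence, $\gamma_i$ converges to $\xi$ locally uniformly outside one point of $\partial\Hn$. By Harnack's inequality, the $\lambda_{y_i}$ are bounded by a fixed finite measure without atoms. Therefore $\lambda_{x_i}$ tends to the Dirac mass at $\xi$. So for continuous $\varphi$, the function $x\mapsto\int\varphi\,d\lambda_x$ has boundary values $\varphi$ and is its Poisson integral.
\end{proof}

Let $\mathcal I$ be the Fisher form of $(\hat\mu_x)$ and put $f=\operatorname{tr}\mathcal I$. The second marginal gives $\mathcal I\geq(m^2/n)g$. Hence
\begin{equation}\label{eq:fisher}
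f\geq m^2\quad\text{and}\quad\mathcal I\leq\big(m^2/n+f-m^2\big)g.
\end{equation}
We bound $f-m^2$ by the computation in Yau's gradient estimate. For the use of that estimate with harmonic measures on closed manifolds, see Wang \cite{Wa}.

\begin{lemma}\label{lem:bochner}
We have $\int_{\{r\geq2/n\}}(f-m^2)\leq n^C\,\vol(\Sigma)$.
\end{lemma}

\begin{proof}
Let $h=h_b$ be one of the densities, and put $u=\log h$ and $W=|\nabla u|^2$. Then $\Delta u=-W$, and Bochner's formula reads
$$\tfrac12\Delta W=\sum_{i,l}u_{il}^2-\langle\nabla u,\nabla W\rangle-mW.$$
Use an orthonormal frame whose first vector is parallel to $\nabla u$. Then $2Wu_{11}=\langle\nabla u,\nabla W\rangle$, and so
$$\sum_{i,l}u_{il}^2\geq\frac{(W+u_{11})^2}m\geq\frac{W^2+\langle\nabla u,\nabla W\rangle}m.$$
Multiplying by $h$ and using $\Delta h=0$, we obtain
$$h\,\Big(\frac{W^2}m-mW\Big)\leq\Div(hV_b),\qquad V_b=\frac12\nabla W+\Big(\frac12-\frac1m\Big)W\nabla u.$$
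Now integrate over $b$. The vector field $V=\int V_b\,d\hat\mu_x(b)$ is $\Lambda$-invariant, because $\nabla\log h_b$ does not depend on the reference measure. Also $\int W\,d\hat\mu_x=f$ and $\int W^2d\hat\mu_x\geq f^2$. Together with (\ref{eq:fisher}), this gives
$$m(f-m^2)\leq f(f-m^2)/m\leq\Div V\quad\text{on }M-\Sigma.$$
By Lemma \ref{lem:der}, $|V|\leq n^C$ on $\{r\geq1/n\}$. Multiply by the $n$-Lipschitz function $\min\{1,(nr-1)_+\}$ and integrate by parts. The lemma follows, since
\begin{equation}\label{eq:thin}
\vol\{r\leq2/n\}\leq2\pi\,\vol(\Sigma)\int_0^{2/n}\sinh s\,\cosh^{n-2}s\,ds\leq C\,\vol(\Sigma).\qedhere
\end{equation}
\end{proof}

\subsection{The map $\Phi$}

We now modify the first marginal near the singular set.

\begin{proposition}\label{prop:Phi}
There is a smooth $j$-equivariant family $(\mu_x)_{x\in Y}$ of measures on $\partial\Hn$ without atoms, with speed $L$ and barycenter map $\Phi$, such that:
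\begin{enumerate}
\item the family is harmonic on $\{r>1/n\}$;
\item $F\circ\Phi=G\circ q$ for a smooth map $G:\Hn\to\Hn$ commuting with $\Gamma$;
\item the function $\kappa=\max\{1,nL^2/m^2\}$ satisfies
$$\int_M(\kappa^{p/2}-1)\leq n^C\,\vol(\Sigma).$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(\mu^0_x)$ be the first marginal of $(\hat\mu_x)$. By Lemma \ref{lem:der}, its speed is at most $Cn/\min\{1,r\}$. Put $\delta_1=\min\{\delta,1/n\}$ and choose a smooth function $\varepsilon$ on $\Sigma$ with
$$\delta_1/10\leq\varepsilon\leq\delta_1/5,\qquad|\nabla\varepsilon|\leq1.$$
For $z\in\wX-Y$, let $\bar\mu_z$ be the mean of $\mu^0$ over the whole normal circle of radius $\varepsilon(z)$ about $z$ in $\wX$. When $z$ moves at unit speed and the normal directions are transported in parallel, the points of the circle move at speed at most $3$. By the Cauchy--Schwarz inequality, $(\bar\mu_z)$ has speed at most $Cn/\varepsilon(z)$. This bound does not depend on the local degree.

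Fix a smooth function $\theta_0:[0,\infty)\to[0,\pi/2]$ equal to $0$ on $[0,1/2]$ and to $\pi/2$ on $[1,\infty)$. For $x=\exp_zv$ with $v$ normal and $|v|<\delta(z)/2$, define
$$\mu_x=(\sin^2\theta)\,\mu^0_x+(\cos^2\theta)\,\bar\mu_z,\qquad\theta=\theta_0(|v|/\varepsilon(z)).$$
Elsewhere put $\mu_x=\mu_x^0$. This is a smooth equivariant family without atoms, and (1) holds. The map $F\circ\Phi$ is $\rho$-equivariant, so it descends to the complement of the axes. Near an axis it is a smooth function of the nearest point $z$ alone. This proves (2).

Suppose that $|v|\leq\varepsilon(z)$. The projection $x\mapsto z$ is $1$-Lipschitz, $|\nabla\theta|\leq C/\varepsilon(z)$, and $r\geq\varepsilon(z)/2$ wherever $\theta\neq0$. Moreover $\sin\theta\,\|\varphi\|_{L^2(\mu_x^0)}$ and $\cos\theta\,\|\varphi\|_{L^2(\bar\mu_z)}$ are both at most $\|\varphi\|_{L^2(\mu_x)}$. Differentiating $\int\varphi\,d\mu_x$, we therefore get $L(x)\leq Cn/\varepsilon(z)$.

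Now let $x$ be any point with $r(x)<2/n$, and let $z$ be a nearest point of $\Sigma$. Either the last estimate applies, or the family is unmodified near $x$ and $r(x)>\varepsilon(z)$. In both cases $L(x)\leq n^C/\delta(z)$. Integrating in normal coordinates as in (\ref{eq:thin}), and using (\ref{eq:tube}), we find
$$\int_{\{r<2/n\}}\kappa^{p/2}\leq n^C\int_\Sigma\delta^{-p}\leq n^C\,\vol(\Sigma).$$
On $\{r\geq2/n\}$ we have $\kappa\leq n^C$, and $\kappa-1\leq f-m^2$ by (\ref{eq:fisher}). Hence $\kappa^{p/2}-1\leq n^C(f-m^2)$ there, and (3) follows from Lemma \ref{lem:bochner}.
\end{proof}

\section{High dimensional case}\label{sec:high}

Suppose that $n$ is large and that $X$ is homotopy equivalent to a closed hyperbolic manifold. We keep the notation of Section \ref{sec:maps} and put
$$\epsilon=\exp(-\sqrt n),\qquad t=\epsilon^{1/4}.$$
Thus $t$ tends to zero faster than any power of $n$, but more slowly than any exponential. Call $x\in Y$ \emph{good} if
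$$\kappa(x)\leq1+\epsilon,\qquad J(d\Phi_x)\geq1-\epsilon,\qquad J(dF_{\Phi(x)})\geq1-\epsilon.$$
This condition is $\Lambda$-invariant. Let $Z\subset M$ be the complement of the image of the good points.

\begin{lemma}\label{lem:bad}
We have $\vol(Z)\leq n^C\epsilon^{-1}\vol(\Sigma)$.
\end{lemma}

\begin{proof}
Write $J_\Phi=J(d\Phi_x)$ and $J_F=J(dF_{\Phi(x)})$. By Proposition \ref{prop:upper} and Lemma \ref{lem:F}, $J_\Phi\leq\kappa^{p/2}$ and $J_F\leq1$. By Proposition \ref{prop:lower}, $\int_MJ_\Phi J_F\geq\vol(M)$. So Proposition \ref{prop:Phi} shows that both of the nonnegative functions
$$\kappa^{p/2}-1\quad\text{and}\quad\kappa^{p/2}-J_\Phi J_F$$
have integral at most $n^C\vol(\Sigma)$. A point at which both are at most $\epsilon$ is good.
\end{proof}

Let $\Omega\subset M$ be the union of the normal circles with radius in $[1/20,1/10]$ about the points $z\in\Sigma$ with $\delta(z)\geq1/4$. These circles lie in the embedded tube of Section \ref{sec:tube}. So they are pairwise disjoint meridians, and $r\geq1/20$ on $\Omega$. By (\ref{eq:tube}),
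\begin{equation}\label{eq:Omega}
\frac{\vol(\Omega)}{\vol(\Sigma)}\geq\pi\int_{1/20}^{1/10}\sinh s\,\cosh^{n-2}s\,ds\geq\frac{\cosh^{n-2}(1/20)}{200}.
\end{equation}

\begin{lemma}\label{lem:circle}
One of these circles contains a point outside $Z$ and satisfies, at all points above it in $Y$,
$$|\Phi^*g-g|\leq n^Ct\quad\text{and}\quad|\nabla d\Phi|\leq n^Ct.$$
\end{lemma}

\begin{proof}
Let $Z'$ be the union of $Z$ and the set of $x\in M$ such that $\exp_x(tv)\in Z$ for a proportion at least $1/n$ of the unit vectors $v$ at $x$. Since the geodesic flow preserves the Liouville measure, $\vol(Z')\leq(n+1)\vol(Z)$. By Lemma \ref{lem:bad} and (\ref{eq:Omega}), $\vol(Z')<t\,\vol(\Omega)$ for large $n$. So $Z'$ occupies a proportion less than $t$ of one of the circles. This circle has length less than $1$. Hence each of its points is within arc length $t$ of one of its points outside $Z'$.

Let $x\in Y$ lie above a point of the circle outside $Z'$, and put $\beta=\Phi^*g-g$. By choosing an orthonormal basis at random, we find one, say $v_1,\ldots,v_n$, for which all the points $\exp_x(tv_i)$ are good. Proposition \ref{prop:upper} gives $|\beta|\leq n^Ct^2$ at these points and at $x$, and also $H(x)\leq\frac14\Id$. The family is harmonic on the hyperbolic ball $B(x,1/40)$. So Lemma \ref{lem:reg} gives $|\nabla^2\beta|\leq n^C$ on $B(x,2t)$. By Taylor's formula along the geodesics,
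$$|\nabla_{v_i}\beta(x)|\leq n^Ct\qquad(i=1,\ldots,n).$$
It follows that $|\beta|+|\nabla\beta|\leq n^Ct$ on $B(x,2t)$, and hence above the whole circle. Finally,
$$2\langle\nabla d\Phi(u,v),d\Phi(v')\rangle=(\nabla_u\beta)(v,v')+(\nabla_v\beta)(u,v')-(\nabla_{v'}\beta)(u,v).$$
Since $d\Phi$ is close to a linear isometry between spaces of the same dimension, this bounds $\nabla d\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:high}]
Let $R$ be the radius of the circle given by Lemma \ref{lem:circle}, and let $l=2\pi\sinh R$ be its length. Lift it to a unit speed path $c:[0,l]\to Y$ starting at a good point. Then $c(l)=\tau c(0)$ for a nontrivial $\tau\in N$. Let $T=c'$ and let $U$ be the inward radial unit vector, so that
$$\nabla_TT=(\coth R)\,U,\qquad\nabla_TU=-(\coth R)\,T.$$
Regard $y=\Phi\circ c$, $u=d\Phi(T)$ and $v=d\Phi(U)$ as paths in $\mathbb R^{n,1}$. They satisfy
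\begin{align*}
y'&=u,\\
u'&=\langle u,u\rangle y+(\coth R)\,v+\nabla d\Phi(T,T),\\
v'&=\langle u,v\rangle y-(\coth R)\,u+\nabla d\Phi(T,U).
\end{align*}
Use the Euclidean norm associated with $y(0)$. As $y$ has length at most $2$, this norm is comparable to the hyperbolic norm along $y$, up to an absolute constant. By Lemma \ref{lem:circle}, the triple $(y,u,v)$ solves the linear system
$$y'=u,\qquad u'=y+(\coth R)\,v,\qquad v'=-(\coth R)\,u$$
up to errors of size $n^Ct$. The $3\times3$ matrix of this system is bounded by an absolute constant, and its eigenvalues are $0$ and $\pm i/\sinh R$. So all exact solutions have period $l$. Variation of constants gives
$$d\big(y(0),j(\tau)y(0)\big)=d(y(0),y(l))\leq n^Ct.$$
On the other hand, $c(0)$ is good, so Proposition \ref{prop:upper} applies to $F$ at $y(0)$. Lemma \ref{lem:F} then shows that this distance is at least $\frac12n^{-C_1}$. This is a contradiction once $n$ exceeds an absolute constant.
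\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sym}]
By Tukia's theorem \cite{Tu}, a finitely generated group quasi-isometric to $\Hn$, $n\geq3$, acts properly and cocompactly on $\Hn$ by isometries. Since $X$ is aspherical and $\pi_1(X)$ is torsion free, the first assertion follows from Theorem \ref{thm:high}.

Suppose that $X$ is homotopy equivalent to a closed locally symmetric manifold $X'$. Then $X'$ is aspherical with word hyperbolic fundamental group, so it has rank one and negative curvature. It admits a map of nonzero degree to $M$. The real hyperbolic case is excluded by Theorem \ref{thm:high}. In the complex hyperbolic case a finite covering of $X'$ is K\"ahler, and its map to $M$ is homotopic to a harmonic map. By Sampson's theorem \cite{Sa} this harmonic map has rank at most $2$, and hence degree zero. In the remaining cases $\pi_1(X')$ has property (T), so its image in $\Gamma$ fixes a point of $\Hn$ \cite{BHV}, and the degree is again zero.
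\end{proof}

\begin{remark}
Regularity can be weakened to the assumption that the local degree is constant over each component of $\Sigma$. The Galois closure of such a covering has the same local degrees. It is therefore an unbranched covering of $X$, and Theorems \ref{thm:high} and \ref{thm:even} apply to it.
\end{remark}

\section{Even dimensional case}\label{sec:even}

Let $n\geq4$ be even, and suppose that $X$ is homotopy equivalent to a closed hyperbolic manifold. Only the map $F$ is needed here. Put $O=j(\Lambda)\backslash\Hn$. Let $\Sigma_i$ be the components of $\Sigma$ and let $k_i$ be the local degree over $\Sigma_i$. We assume that all $k_i\geq3$.

Counting cells, we have
$$\frac{\chi(X)}{\deg\pi}=\chi(M)-\sum_i\Big(1-\frac1{k_i}\Big)\chi(\Sigma_i).$$
A closed hyperbolic manifold of even dimension $d$ has volume $\frac12(-1)^{d/2}\vol(S^d)\chi$, and $\vol(S^n)=(2\pi/m)\vol(S^{n-2})$. Therefore
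\begin{equation}\label{eq:GB}
\vol(O)-\vol(M)=\frac{2\pi}m\sum_i\Big(1-\frac1{k_i}\Big)\vol(\Sigma_i).
\end{equation}
This is the value which the Schl\"afli formula would give if the cone angles could be deformed from $2\pi$ to $2\pi/k_i$. We show that $F$ loses more volume than this when the $k_i$ are large. Let $O_{\mathrm{thin}}\subset O$ be the image of the set of $y\in\Hn$ with $d(y,j(\tau)y)<a_n$ for some nontrivial $\tau\in N$.

\begin{lemma}\label{lem:loss}
There is $c_n>0$, depending only on $n$, such that
$$\vol(O)-\vol(M)\geq c_n\vol(O_{\mathrm{thin}}).$$
\end{lemma}

\begin{proof}
By (\ref{eq:bar}) and Lemma \ref{lem:F},
$$|\Jac F|^2\leq\Big(\frac{m^2}n\Big)^n\frac{\det H_F}{\det(\Id-H_F)^2}.$$
By \cite[Appendice B]{BCG}, the right side is at most $1$, with equality only for $H_F=\Id/n$. If the largest eigenvalue of $H_F$ is $1-s$, then the quotient of determinants is at most $s^{n-3}(1-s)^{-2}$, which tends to zero with $s$. By compactness, if $|\Jac F|$ is close to $1$, then $H_F$ is close to $\Id/n$. In that case (\ref{eq:bar}) bounds the singular values of $dF$ by a number close to $1$, so they are all close to $1$. Lemma \ref{lem:F} now gives $|\Jac F|\leq1-c_n$ on $O_{\mathrm{thin}}$.

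The map $j(\pi_1(X))\backslash\Hn\to M$ induced by $F$ agrees with $\pi$ on fundamental groups, so its degree is $\pm\deg\pi$. Hence $\vol(M)\leq\int_O|\Jac F|$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:thin}
There is $b_n>0$, depending only on $n$, such that
$$\vol(O_{\mathrm{thin}})\geq\frac{2\pi}m\sum_i\frac{(b_nk_i)^m-1}{k_i}\,\vol(\Sigma_i).$$
\end{lemma}

\begin{proof}
Let $\wA$ be a component of $\wX-Y$ above $\Sigma_i$, and let $A^\#\subset\Hn$ be the fixed subspace of $j(R_{\wA})$. The stabilizer $\Lambda_{\wA}$ of $\wA$ is the normalizer of $R_{\wA}$. It acts cocompactly on $A^\#$, because only finitely many conjugates of $j(R_{\wA})$ fix a point of a given compact set. The quotient $\Lambda_{\wA}/R_{\wA}\cong\pi_1(\Sigma_i)$ is torsion free. So $j(\Lambda_{\wA})\backslash A^\#$ is a closed hyperbolic manifold homotopy equivalent to $\Sigma_i$. It has dimension $n-2$ and, by the Gauss--Bonnet formula, volume $\vol(\Sigma_i)$. Since $k_i\geq3$, the group $j(R_{\wA})$ is generated by the rotation about $A^\#$ through $2\pi/k_i$.

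Choose $b_n$ so that $2\pi b_n$ is less than both $a_n$ and the Margulis constant of $\Hn$. Consider the tube about $A^\#$ of radius $r_i$, where $\sinh r_i=b_nk_i$. The generating rotation moves each point of this tube by at most $2\pi b_n$. Thus the tube projects into $O_{\mathrm{thin}}$.

Suppose that the tubes associated with $\wA$ and $\wA'$ meet. By the Margulis lemma, $R_{\wA}$ and $R_{\wA'}$ generate a virtually nilpotent group. Being a subgroup of a uniform lattice, it is virtually cyclic. So it has a finite normal subgroup whose quotient is trivial, infinite cyclic or infinite dihedral. This finite subgroup contains the squares of the generators of $R_{\wA}$ and $R_{\wA'}$, which are nontrivial. It fixes a point of $\wX$, and this point lies in $\wA\cap\wA'$. Hence $\wA=\wA'$.

It follows that the quotients of the tubes by their stabilizers embed disjointly in $O_{\mathrm{thin}}$, one for each $i$. Their volumes are
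$$\frac{2\pi}{k_i}\cdot\frac{\cosh^mr_i-1}m\,\vol(\Sigma_i),$$
and $\cosh r_i\geq b_nk_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:even}]
Equation (\ref{eq:GB}) and Lemmas \ref{lem:loss} and \ref{lem:thin} imply that
$$c_n\big((b_nk_i)^{n-1}-1\big)\leq k_i-1$$
for at least one $i$. This bounds $\min_ik_i$ in terms of $n$ alone. By Theorem \ref{thm:high}, only the finitely many dimensions $n<n_0$ can occur. So the bound can be chosen independent of $n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem{BBCG} L. Bessi\`eres, G. Besson, G. Courtois and S. Gallot, \emph{Differentiable rigidity under Ricci curvature lower bound}, Duke Math. J. 161 (2012), 29--67.

\bibitem{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.

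\bibitem{CE} H. Cohn and N. Elkies, \emph{New upper bounds on sphere packings I}, Ann. of Math. 157 (2003), 689--714.

\bibitem{DE} A. Douady and C. Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. 157 (1986), 23--48.

\bibitem{FH} J. Faraut and K. Harzallah, \emph{Distances hilbertiennes invariantes sur un espace homog\`ene}, Ann. Inst. Fourier 24 (1974), 171--217.

\bibitem{FP} J. Fine and B. Premoselli, \emph{Examples of compact Einstein four-manifolds with negative curvature}, J. Amer. Math. Soc. 33 (2020), 991--1038.

\bibitem{Ga} L. Garnett, \emph{Foliations, the ergodic theorem and Brownian motion}, J. Funct. Anal. 51 (1983), 285--311.

\bibitem{Gr} M. Gromov, \emph{Foliated Plateau problem, part I: minimal varieties}, Geom. Funct. Anal. 1 (1991), 14--79.

\bibitem{GT} M. Gromov and W. Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. 89 (1987), 1--12.

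\bibitem{Ha} U. Hamenst\"adt, \emph{The geometry of branched coverings of hyperbolic manifolds}, arXiv:2605.01027.

\bibitem{HJ} U. Hamenst\"adt and F. J\"ackel, \emph{Negatively curved Einstein metrics on Gromov--Thurston manifolds}, arXiv:2411.12956.

\bibitem{Sa} J. H. Sampson, \emph{Applications of harmonic maps to K\"ahler geometry}, Contemp. Math. 49 (1986), 125--134.

\bibitem{SV} A. Sisto and G. Viaggi, \emph{Distinguishing Gromov--Thurston manifolds using algebraic Dehn fillings}, arXiv:2606.27074.

\bibitem{Tu} P. Tukia, \emph{On quasiconformal groups}, J. Analyse Math. 46 (1986), 318--346.

\bibitem{Wa} X. Wang, \emph{Harmonic functions, entropy, and a characterization of the hyperbolic space}, J. Geom. Anal. 18 (2008), 272--284.

\end{thebibliography}

\end{document}
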